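\documentclass{amsart}
\usepackage{amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\qbinom}{\genfrac{[}{]}{0pt}{}}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\bbR}{\mathbb R}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\ce}{\check e}
\newcommand{\cf}{\check f}
\newcommand{\ceps}{\check\epsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\id}{id}

\title[Littelmann paths as Legendre transforms]{Littelmann paths as Legendre transforms, and base change for the Mirkovi\'c-Vilonen, semicanonical and quiver Hecke bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

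\begin{document}

\begin{abstract}
We show that the Lakshmibai-Seshadri path of a crystal element is the Legendre transform of its distances to the Demazure crystals.
We deduce that the triangularity with the path basis, which Littelmann conjectured for the canonical basis, is shared by the Mirkovi\'c-Vilonen basis, the semicanonical basis and the bases given by quiver Hecke algebras over arbitrary fields, in every symmetrizable Kac-Moody type in which they are defined.
Each of these bases yields a standard monomial theory and satisfies the formulas for the Chevalley generators conjectured by R\"ohrich.
\end{abstract}

\maketitle

\section{Introduction}

The integrable highest weight modules $V(\lambda)$ of a symmetrizable Kac-Moody algebra $\frakg$ carry several distinguished bases.
Besides the canonical basis there are the semicanonical basis \cite{Lus00}, the Mirkovi\'c-Vilonen basis \cite{BKK} and, for each field, the basis defined by the quiver Hecke algebras over that field \cite{KL}.
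They have the same crystal $B(\lambda)$ but are different in general.
Standard monomial theory works with yet another basis, the path vectors, which Littelmann \cite{Lit98} built from Lakshmibai-Seshadri paths and the quantum Frobenius splitting; see \cite{CFL} for their geometric meaning.

Littelmann conjectured that the path vectors are triangular with respect to the dual canonical basis.
Special cases are due to Marsh \cite{Mar} and to Caldero and Littelmann \cite{CL}.
Recently R\"ohrich \cite{Roh} settled the classical types and $G_2$ for the model of standard Young tableaux.
He reduced the problem to two conjectures on the action of the Chevalley generators and showed that these pass to tensor products.
His argument rests on the quasi-$\mathcal R$-matrix and does not apply to the other bases.
For those, the comparisons with the path model that we know of concern the index sets \cite{GL,Sav}, or tensor products of basis vectors \cite{BGL}.

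The purpose of this paper is to show that the triangularity is not a special feature of the canonical basis.
It comes from a formula for the paths themselves.
Let $U$ be the negative half of the enveloping algebra, and let $U_\mu$ be spanned by the monomials of degree $\mu \in Q_+$.
For a reduced decomposition $w = s_{j_r}\cdots s_{j_1}$ let $D_w \subseteq U$ be spanned by the monomials $f_{j_r}^{a_r}\cdots f_{j_1}^{a_1}$, and for $b \in B(\infty)$ put
\[
    d_w(b) := -\wt\bigl( (\te^*_{j_r})^{\max} \cdots (\te^*_{j_1})^{\max} b \bigr) \in Q_+ .
\]
This vanishes exactly on the Demazure crystal of $w$, and we think of it as the distance from $b$ to that crystal.
Let $\eta$ be a concatenation of straight-line paths to dominant weights, with $\eta(1) = \lambda$.
Write $\pi_b$ for the path corresponding to $b \in B(\lambda) \subseteq B(\infty)$ in the model $B(\eta)$.

\begin{introtheorem}[Theorem \ref{thm:legendre}]
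\label{intro:legendre}
For all $t \in [0,1]$ we have, with the maximum taken in the dominance order,
\[
    \pi_b(t) = \max_{w \in W} \bigl( w\eta(t) - d_w(b) \bigr).
\]
\end{introtheorem}

The right-hand side involves no root operators, and it can be read off from a suitable basis vector.
We call a biperfect basis $\{u_b\}$ of $U$ \emph{adapted} if each space $\sum_{\mu \preceq \nu} U_\mu D_w$ is spanned by the $u_b$ with $d_w(b) \preceq \nu$.
For the dual basis $\{\phi_b\}$ this says that $d_w(b)$ is the least $\mu$ with $\phi_b(U_\mu D_w) \neq 0$.
Thus $\pi_b$ is a Newton polygon of the function $\phi_b$.

\begin{introtheorem}[Proposition \ref{prop:canonical} and Theorem \ref{thm:examples}]
\label{intro:examples}
The following bases are adapted:
\begin{enumerate}
\item the basis dual to the Mirkovi\'c-Vilonen basis, for $\frakg$ of finite type;
\item the semicanonical basis, for $\frakg$ symmetric;
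\item the basis dual to the simple modules of the quiver Hecke algebras over any field, for $\frakg$ symmetrizable;
\item the canonical basis, for $\frakg$ symmetrizable.
\end{enumerate}
\end{introtheorem}

In the next statement $\trianglelef$ is Littelmann's lexicographic order, $\succeq$ is pointwise dominance of paths, and basis vectors are indexed by paths.

\begin{introtheorem}[Theorems \ref{thm:action}, \ref{thm:base-change} and \ref{thm:products}]
\label{intro:main}
Every adapted basis has the following properties, for every $\eta$ as above.
\begin{enumerate}
\item The path monomials satisfy $F(\pi)v_\lambda = u_\pi + \sum_{\pi' \triangleleft \pi} c_{\pi,\pi'} u_{\pi'}$.
\item Both conjectures of \cite[Section 3.4]{Roh} hold for it.
\item At $q = 1$, a product $\phi_{\pi_1}\phi_{\pi_2}$ only involves $\phi_\pi$ with $\pi \trianglerighteq \pi_1*\pi_2$ and $\pi \preceq \pi_1*\pi_2$. If $\pi_1*\pi_2$ is standard, then $\phi_{\pi_1*\pi_2}$ has coefficient $1$.
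\end{enumerate}
\end{introtheorem}

Hence the path vectors are triangular with respect to the duals of all the bases in Theorem \ref{intro:examples} (Corollary \ref{cor:path-vectors}).
Case (4) is Littelmann's conjecture.
Theorem \ref{intro:legendre} also gives a closed formula for the path of a component of Lusztig's nilpotent variety in every symmetric type (Corollary \ref{cor:nilpotent}).

Several ideas are borrowed.
Lemma \ref{lem:closure} is Kashiwara's; compare \cite{Kas93,Kas05}.
Lemma \ref{lem:diagonal} is a crystal form of the decomposition used in \cite{LL}.
Strings as leading terms appear in \cite{Kav}, and their interplay with positivity in \cite{FO}.
Orders on $B(\infty)$ that control base changes were studied in \cite{Bau}, and our condition is akin to pointedness in cluster theory \cite{Qin}.
Tropical formulas for a different map, the Pitman transform, are found in \cite{BBO}.

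Section \ref{sec:prelim} collects the results we quote.
In Section \ref{sec:main} we study the distances (Section \ref{sec:distance}), prove the formula (Section \ref{sec:formula}) and translate it into the orders on paths (Section \ref{sec:orders}).
Theorem \ref{intro:main} is proved in Sections \ref{sec:action} and \ref{sec:base-change}, and Theorem \ref{intro:examples} is completed in Section \ref{sec:examples}.

\section{Preliminaries}
\label{sec:prelim}

Our conventions for quantum groups, crystals and paths are those of \cite{Kas91} and \cite[Section 2]{Roh}.

\subsection{Enveloping algebras}

Let $\frakg$ be a symmetrizable Kac-Moody algebra with simple roots $\alpha_i$ and coroots $h_i$ ($i \in I$), weight lattice $P$ and Weyl group $W$.
On $P \otimes \bbR$ we write $\xi \succeq \xi'$ if $\xi - \xi' \in \sum_i \bbR_{\ge 0}\alpha_i$.
For $w$ in $W$ or in $W/W_\lambda$ we write $s_i \star w$ for the larger of $w$ and $s_iw$ in the Bruhat order.
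The map $w \mapsto s_i \star w$ is order preserving.

We treat two settings at once.
In the \emph{quantum setting} $U = U_q^-(\frakg)$ over $\mathbb Q(q)$.
In the \emph{classical setting} $U = U(\mathfrak n^-)$ over $\mathbb C$ and $q = 1$; here the graded dual $U^\vee$ is a commutative algebra.
The highest weight vector of $V(\lambda)$ is $v_\lambda$.
For dominant weights with $\lambda = \lambda' + \lambda''$ let
\[
    \psi\colon V(\lambda) \to V(\lambda') \otimes V(\lambda''), \qquad v_\lambda \mapsto v_{\lambda'} \otimes v_{\lambda''},
\]
be the Cartan embedding.

The Demazure module $V_w(\lambda)$ is generated by the extremal vector $v_{w\lambda}$ under the $e_i$.
We recall from \cite{Kas93} that $V_w(\lambda) = D_w v_\lambda$, so that $D_w$ does not depend on the reduced decomposition, and that
\begin{equation}
\label{eq:demazure}
    \sum_n f_i^n V_w(\lambda) = V_{s_i \star w}(\lambda), \qquad
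    v_{\sigma\lambda} \in V_w(\lambda) \iff \sigma W_\lambda \le wW_\lambda .
\end{equation}

\subsection{Crystals and the canonical basis}

Let $\{G(b)\}_{b \in B(\infty)}$ be the canonical basis, and put $|b| := -\wt b \in Q_+$.
We identify $B(\lambda)$ with the set of $b \in B(\infty)$ such that $\epsilon_i^*(b) \le \langle h_i, \lambda\rangle$ for all $i$.
For $b \in B(\lambda)$ we put $\wt b = \lambda - |b|$ and $G_\lambda(b) = G(b)v_\lambda$.

\subsubsection*{Strings}
Let $(j_1, j_2, \dots)$ be a sequence in $I$ containing each index infinitely often.
For $b \in B(\infty)$ define $b^{(0)} := b$ and
\[
    a_k(b) := \epsilon^*_{j_k}(b^{(k-1)}), \qquad b^{(k)} := (\te^*_{j_k})^{a_k(b)} b^{(k-1)} .
\]
The \emph{string} $a(b) = (a_k(b))_k$ is finitely supported and determines $b$.
Its entries beyond the $r$-th determine $b^{(r)}$.
We order strings lexicographically and put $f^{(a)} := \cdots f_{j_2}^{(a_2)} f_{j_1}^{(a_1)}$.
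Kashiwara's embedding theorem \cite[Theorem 2.2.1]{Kas93} gives, for every $r$:
\begin{enumerate}
\item[(E1)] either $(\tf_i b)^{(r)} = b^{(r)}$, or $(\tf_i b)^{(r)} = \tf_i(b^{(r)})$ and the first $r$ entries of $a(b)$ and $a(\tf_i b)$ agree;
\item[(E2)] $\epsilon_i(b^{(r)}) \le \epsilon_i(b)$.
\end{enumerate}
Whenever $w \in W$ is given, we choose the sequence such that $w = s_{j_r}\cdots s_{j_1}$ is reduced.
Then
\begin{equation}
\label{eq:distance}
    d_w(b) = |b^{(r)}| = \sum_{k > r} a_k(b)\alpha_{j_k} .
\end{equation}

\subsubsection*{Similarity}
For $m \ge 1$ there is an injection $S_m\colon B(\infty) \to B(\infty)$ which fixes the highest element $b_\infty$, satisfies $S_m\tf_i = \tf_i^m S_m$, and multiplies all $\epsilon_i$ and all strings by $m$ \cite{Kas96}.
It maps $B(\lambda)$ to $B(m\lambda)$.
In particular $(S_mb)^{(r)} = S_m(b^{(r)})$ and $d_w(S_mb) = m\,d_w(b)$.

\subsubsection*{Demazure crystals}
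Let $B_w(\lambda)$ and $B^w(\lambda)$ be the sets of $b$ such that $G_\lambda(b)$ lies in $V_w(\lambda)$ and in $Uv_{w\lambda}$, respectively.
By \cite[Sections 3 and 4]{Kas93}:
\begin{enumerate}
\item[(D1)] if $s_iw > w$, then $B_{s_iw}(\lambda) = \bigcup_n \tf_i^n B_w(\lambda) \setminus \{0\}$;
\item[(D2)] an $i$-string meets $B_w(\lambda)$ in nothing, in its top element, or in the whole string;
\item[(D3)] $B^w(\lambda) \sqcup \{0\}$ is stable under all $\tf_j$, and if $s_iw > w$, then $B^w(\lambda) = \bigcup_n \te_i^n B^{s_iw}(\lambda) \setminus \{0\}$.
\end{enumerate}

\subsubsection*{Tensor products}
We write $b \mapsto b' \otimes b''$ for the Cartan embedding of crystals $B(\lambda) \to B(\lambda') \otimes B(\lambda'')$.
By \cite[Theorem 2.7 and Proposition 2.11]{BW},
\begin{equation}
\label{eq:tensor}
    \psi(G_\lambda(b)) \in G_{\lambda'}(b') \otimes G_{\lambda''}(b'') + \sum_{\xi \succ \wt b'} V(\lambda')_\xi \otimes V(\lambda'') .
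\end{equation}

\subsection{Biperfect bases}

A weight basis $\{u_b\}_{b \in B(\infty)}$ of $U$ with $u_{b_\infty} = 1$ is \emph{biperfect} if, for all $i$ and $n$,
\begin{enumerate}
\item $f_i^nU$ is spanned by the $u_b$ with $\epsilon_i(b) \ge n$;
\item $f_i^{(n)}u_b \equiv u_{\tf_i^n b}$ modulo $f_i^{n+1}U$ whenever $\epsilon_i(b) = 0$;
\end{enumerate}
and the same holds for right multiplication with $\epsilon_i^*$ and $\tf_i^*$.
This is the dual form of the notion in \cite{BKK}.
The canonical basis is biperfect in both settings.
The vectors $u_bv_\lambda$ with $b \in B(\lambda)$ form a basis of $V(\lambda)$, and the others vanish.
We denote the dual basis by $\{\phi_b\}$.
The definition implies
\begin{equation}
\label{eq:left}
    \phi_{\tf_i^n b}(f_i^{(n)}u_b) = \qbinom{\epsilon_i(b)+n}{n}_i
\end{equation}
and, for $p = \epsilon_i^*(b)$ and $u \in U$,
\begin{equation}
\label{eq:right}
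    \phi_b(uf_i^{p+1}) = 0, \qquad \phi_b(uf_i^{(p)}) = \phi_{(\te_i^*)^pb}(u).
\end{equation}

\begin{lemma}
\label{lem:strings}
Let $\{u_b\}$ be biperfect.
\begin{enumerate}
\item $\phi_b(f^{(a)})$ is $0$ for $a > a(b)$ and $1$ for $a = a(b)$.
\item If the first $r$ entries of $a(b)$ and $a(c)$ agree, then $\phi_c(u\,u_b) = \phi_{c^{(r)}}(u\,u_{b^{(r)}})$ for all $u \in U$.
\item In the classical setting, for any $b', b''$ there is $b$ with $a(b) = a(b') + a(b'')$, and $\phi_b$ has coefficient $1$ in $\phi_{b'}\phi_{b''}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows by iterating (\ref{eq:right}).
For (2) it suffices to treat $r = 1$.
With $p = a_1(b)$ we have $u_b \equiv u_{b^{(1)}}f_{j_1}^{(p)}$ modulo $Uf_{j_1}^{p+1}$, and we apply (\ref{eq:right}) to $\phi_c$.

For (3), note that the coproduct of $f^{(a)}$ is $\sum_{a'+a''=a} f^{(a')} \otimes f^{(a'')}$.
By (1), the largest $a$ with $(\phi_{b'}\phi_{b''})(f^{(a)}) \neq 0$ is $a(b') + a(b'')$, and the value there is $1$.
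Again by (1), this $a$ is the largest string of a basis vector occurring in $\phi_{b'}\phi_{b''}$, and the value is its coefficient.
\end{proof}

\subsection{The path model}

Throughout, $\eta = \pi_{\lambda_1} * \dots * \pi_{\lambda_N}$ is a concatenation of straight-line paths to dominant weights $\lambda_k$ with sum $\lambda$.
The $k$-th factor is run through on $[\frac{k-1}{N}, \frac kN]$, and root operators keep this parametrization.
The set
\[
    \widehat B(\eta) := B(\pi_{\lambda_1}) * \dots * B(\pi_{\lambda_N})
\]
of concatenations of LS paths is the tensor product of the crystals $B(\lambda_k)$.
The component $B(\eta)$ of $\eta$ is isomorphic to $B(\lambda)$ \cite{Lit95,Kas96}; its elements are called \emph{standard}.
We write $b \mapsto \pi_b$ for the isomorphism and $\pi \mapsto b_\pi$ for its inverse.
For $x \in [\frac{k-1}{N}, \frac kN)$ let $\tau_\pi(x) \in W/W_{\lambda_k}$ be the direction of $\pi$ immediately after time $x$.

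\subsubsection*{Cutting paths}
The path of $S_mb$ in $B(m\eta)$ is $m\pi_b$ \cite[Lemma 2.4]{Lit95}.
Let $t$ be rational.
If $m$ is divisible enough, then the restrictions of $m\eta$ to $[0,t]$ and $[t,1]$ are again concatenations of straight-line paths to dominant weights.
Their weights are $\lambda' = m\eta(t)$ and $\lambda'' = m\lambda - \lambda'$.
The two pieces of $m\pi_b$ then represent the factors in $S_mb \mapsto b' \otimes b''$, and in particular $\wt b' = m\pi_b(t)$.
We refer to this as \emph{cutting at $t$}.

\subsubsection*{Orders}
Let $\pi, \pi' \in \widehat B(\eta)$.
We write $\pi' \succeq \pi$ if $\pi'(t) \succeq \pi(t)$ for all $t$.
We write $\pi' \triangleleft \pi$ if the paths agree on some $[0,x]$ and $\tau_{\pi'}(x) < \tau_\pi(x)$.
As in \cite{Roh}, $\pi' \succeq_+ \pi$ means that $\pi' \succeq \pi$ and $\pi' \trianglelefteq \pi$.

\subsubsection*{Modified root operators}
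Let $\pi \in B(\eta)$ and $H_i(t) := \langle h_i, \pi(t)\rangle$.
Let $x$ be maximal such that $H_i$ is weakly decreasing on $[0,x]$.
Then $\ceps_i(\pi) := -H_i(x)$ is an integer.
The path $\ce_i^{\max}\pi$ arises by applying $s_i$ to the directions of $\pi$ on $[0,x]$.

Suppose that $H_i$ increases weakly from time $x$ until it first reaches $H_i(x) + n$ at a time $y$, where $n \ge 1$ is an integer.
We then say that $\pi$ \emph{rises by $n$}, and $\cf_i^n\pi$ arises by applying $s_i$ to the directions on $[x,y]$.
Both new paths belong to $B(\eta)$ \cite[Section 3.1]{Roh}.

\subsubsection*{Path monomials}
Put $F(\eta) := 1$.
For $\pi \neq \eta$ there is $i$ with $n := \ceps_i(\pi) > 0$, and we put $F(\pi) := f_i^{(n)}F(\ce_i^{\max}\pi)$.
We allow any choices of $i$; this includes the monomials of \cite{Lit98} and \cite[Section 3.3]{Roh}.
For $\eta = \pi_\lambda$ and his choices, Littelmann \cite{Lit98} showed that the path vectors $p_\pi$ satisfy
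\begin{equation}
\label{eq:path-vectors}
\begin{gathered}
    p_\pi(F(\pi')v_\lambda) = 0 \text{ unless } \pi' \trianglerighteq \pi, \\
    p_\pi(F(\pi)v_\lambda) \text{ is a root of unity.}
\end{gathered}
\end{equation}

\section{Base change between adapted bases and path bases}
\label{sec:main}

\subsection{Distance to the Demazure crystals}
\label{sec:distance}

For $\nu \in Q_+$ and $w \in W$ put
\[
    U(\nu,w) := \sum_{\mu \preceq \nu} U_\mu D_w, \qquad
    V_\lambda(\nu,w) := U(\nu,w)v_\lambda = \sum_{\mu \preceq \nu} U_\mu V_w(\lambda).
\]
Recall that a biperfect basis is \emph{adapted} if every $U(\nu,w)$ is spanned by the $u_b$ with $d_w(b) \preceq \nu$.
Only one inclusion has to be checked.

\begin{lemma}
\label{lem:criterion}
A biperfect basis is adapted if $\phi_b(U_\mu D_w) \neq 0$ implies $\mu \succeq d_w(b)$.
\end{lemma}
\begin{proof}
The hypothesis says that $U(\nu,w)$ is contained in the span in question.
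The monomials $f^{(a(b))}$ with $d_w(b) \preceq \nu$ lie in $U(\nu,w)$ by (\ref{eq:distance}), and they are linearly independent by Lemma \ref{lem:strings} (1).
So the dimensions agree in each weight.
\end{proof}

\begin{lemma}
\label{lem:closure}
In the quantum setting, let $S \subseteq B(\lambda)$ be a finite set such that the span $M$ of $G_\lambda(S)$ is stable under all $e_j$.
Then $M' := \sum_n f_i^nM$ is stable under all $e_j$, and it is spanned by the $G_\lambda(b)$ with $\te_i^{\max}b \in S$.
\end{lemma}
\begin{proof}
Stability follows from the commutation relations.
Consider the subspaces of $M'$ which are stable under $e_i, f_i$ and are spanned by $G_\lambda(T)$, where $T$ is a union of $i$-strings with top elements in $S$.
Let $X$ be a maximal one.
It suffices to show $S \subseteq T$, since then $X = M'$ and $T$ is the stated set.

Suppose otherwise, and choose $b \in S \setminus T$ of maximal weight.
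Then $e_iG_\lambda(b) \in X$.
Kashiwara's operators commute with the projection to $V(\lambda)/X$.
Hence $\te_iG_\lambda(b) \in X$, which forces $\te_ib = 0$, and $f_i^{(n)}G_\lambda(b) \equiv \tf_i^nG_\lambda(b)$ modulo $X$.
Expand this vector in the canonical basis modulo $X$.
The left-hand side shows that the coefficients are bar-invariant Laurent polynomials.
The right-hand side shows that they are regular at $q = 0$, with value $1$ for $\tf_i^nb$ and $0$ otherwise.
Therefore $f_i^{(n)}G_\lambda(b) \equiv G_\lambda(\tf_i^nb)$ for all $n$, where $G_\lambda(0) = 0$.
So we can add the string of $b$ to $T$, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:canonical}
The canonical basis is adapted in both settings, and $d_w$ does not depend on the reduced decomposition of $w$.
\end{proposition}
\begin{proof}
Start in the quantum setting with $M = \sum_{\mu \preceq \nu} U_\mu v_\lambda$, and apply Lemma \ref{lem:closure} for $i = j_r, \dots, j_1$.
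On any given weight space of $U$ the map $u \mapsto uv_\lambda$ is injective for large $\lambda$.
It follows that the span of all $f_{j_1}^{a_1}\cdots f_{j_r}^{a_r}U_\mu$ with $\mu \preceq \nu$ is the span of the $G(b)$ with $|\te_{j_r}^{\max}\cdots\te_{j_1}^{\max}b| \preceq \nu$.
Applying $*$ gives the first claim.
The independence follows because $U(\nu,w)$ only depends on $w$.
The hypothesis of Lemma \ref{lem:criterion} specializes to $q = 1$.
\end{proof}

From now on we write $u_b$ for $u_bv_\lambda$ when $\lambda$ is understood.

\begin{lemma}
\label{lem:support}
Let $\{u_b\}$ be adapted and $w \in W$.
\begin{enumerate}
\item If $u_c$ occurs in $f_i^{(n)}u_b$, then $d_w(c) \preceq d_w(b) + n\alpha_i$.
\item If $u_c$ occurs in $e_iu_b$, or in the vector with index $b$ of another adapted basis, then $d_w(c) \preceq d_w(b)$.
\item If $u_{c'} \otimes u_{c''}$ occurs in $\psi(u_b)$, then $d_w(c') + d_w(c'') \preceq d_w(b)$.
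\end{enumerate}
\end{lemma}
\begin{proof}
Put $\nu = d_w(b)$, so that $u_b \in V_\lambda(\nu,w)$.
This space is mapped into $V_\lambda(\nu + n\alpha_i,w)$ by $f_i^{(n)}$, it is stable under $e_i$, and it does not depend on the basis.
Since $\psi(V_w(\lambda)) \subseteq V_w(\lambda') \otimes V_w(\lambda'')$, it is mapped by $\psi$ into $\sum_{\nu'+\nu''=\nu} V_{\lambda'}(\nu',w) \otimes V_{\lambda''}(\nu'',w)$.
\end{proof}

\begin{lemma}
\label{lem:inequalities}
Let $b \in B(\lambda)$ and $w \in W$.
\begin{enumerate}
\item $d_w(b) \succeq 0$, with equality if and only if $b \in B_w(\lambda)$.
\item $d_w(b) \succeq w\lambda - \wt b$, with equality if and only if $b \in B^w(\lambda)$.
\item If $b \mapsto b' \otimes b''$, then $d_w(b) \succeq d_w(b') + d_w(b'')$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the canonical basis.
Part (1) holds because $V_\lambda(0,w) = V_w(\lambda)$.
All weights of $V_\lambda(\nu,w)$ are $\succeq w\lambda - \nu$, and its weight space for $w\lambda - \nu$ is $U_\nu v_{w\lambda}$.
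This gives (2).
Part (3) follows from (\ref{eq:tensor}) and Lemma \ref{lem:support} (3).
\end{proof}

\subsection{The Legendre formula}
\label{sec:formula}

Let $\lambda = \lambda' + \lambda''$ with dominant summands.

\begin{lemma}
\label{lem:diagonal}
If $b \mapsto b' \otimes b''$, then there is $w \in W$ with $b' \in B^w(\lambda')$ and $b'' \in B_w(\lambda'')$.
\end{lemma}
\begin{proof}
For the highest element take $w = \id$.
Suppose that $w$ works for $b$ and that $\tf_ib \neq 0$.
By (D3) the same $w$ works for $\tf_ib$, unless $\tf_i$ acts on $b''$ and $\tf_ib'' \notin B_w(\lambda'')$.
In that case $s_iw > w$ and $\tf_ib'' \in B_{s_iw}(\lambda'')$ by (D1), and $\epsilon_i(b'') = 0$ by (D2).
The tensor product rule gives $\varphi_i(b') = 0$, so $b' \in B^{s_iw}(\lambda')$ by (D3).
Thus $s_iw$ works for $\tf_ib$.
\end{proof}

\begin{proposition}
\label{prop:two-factors}
Let $b \mapsto b' \otimes b''$ and $w \in W$.
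Then $d_w(b) \succeq w\lambda' - \wt b'$.
Equality holds if and only if $b' \in B^w(\lambda')$ and $b'' \in B_w(\lambda'')$, and in this case
\[
    a(b) = a(b') + a(b'')
\]
for the strings attached to $w$.
\end{proposition}
\begin{proof}
The inequality and the necessity of the two conditions follow from Lemma \ref{lem:inequalities}.
Assume the two conditions, and consider the dual canonical basis at $q = 1$.
By Lemma \ref{lem:strings} (3) some $\phi_c$ with $a(c) = a(b') + a(b'')$ occurs in $\phi_{b'}\phi_{b''}$.
This product is the functional $u \mapsto (\phi_{b'} \otimes \phi_{b''})(\psi(uv_\lambda))$.
Hence $c \in B(\lambda)$, and $G_{\lambda'}(b') \otimes G_{\lambda''}(b'')$ occurs in $\psi(G_\lambda(c))$.

Write $c \mapsto c' \otimes c''$.
By (\ref{eq:tensor}), either $c = b$ or $\wt c' \prec \wt b'$.
On the other hand, (\ref{eq:distance}) and Lemma \ref{lem:inequalities} give
\[
    d_w(c) = d_w(b') + d_w(b'') = w\lambda' - \wt b' .
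\]
So the inequality for $c$ yields $\wt c' \succeq \wt b'$.
Therefore $c = b$.
\end{proof}

\begin{theorem}
\label{thm:legendre}
For $b \in B(\lambda)$ and $t \in [0,1]$ we have
\[
    \pi_b(t) = \max_{w \in W}\bigl( w\eta(t) - d_w(b) \bigr).
\]
On every interval on which $\pi_b$ and $\eta$ are linear, the maximum is attained by a single $w$, and this $w$ represents the direction of $\pi_b$.
\end{theorem}
\begin{proof}
Let $t$ be rational and cut at $t$.
Proposition \ref{prop:two-factors}, applied to $S_mb$ and divided by $m$, gives $\pi_b(t) \succeq w\eta(t) - d_w(b)$ for all $w$.
By Lemma \ref{lem:diagonal} equality holds for some $w$.
By continuity the inequality holds for all real $t$.

Now choose $w$ giving equality at a rational interior point of an interval of linearity.
On this interval $\pi_b - w\eta + d_w(b)$ is an affine function with values in the pointed cone $\sum_i \bbR_{\ge0}\alpha_i$.
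It vanishes at an interior point, hence everywhere.
\end{proof}

If $w$ attains the maximum on a set of times, we say that $w$ \emph{touches} $\pi_b$ there.

\begin{example}
Let $\frakg$ be of type $A_2$, $\eta = \pi_\rho$ and $G(b) = f_1f_2$.
Then
\[
    d_{\id} = d_{s_1} = \alpha_1 + \alpha_2, \qquad d_{s_2} = d_{s_2s_1} = \alpha_1, \qquad d_{s_1s_2} = d_{w_0} = 0 .
\]
For $t \le \frac12$ the maximum is $-t\alpha_1$, attained at $s_1s_2$.
For $t \ge \frac12$ it is $(t-1)\alpha_1$, attained at $s_2$.
We recover the LS path $(s_1s_2, s_2; \frac12, 1)$.
\end{example}

\subsection{Distances and the orders on paths}
\label{sec:orders}

For $\pi = \pi_1 * \dots * \pi_N \in \widehat B(\eta)$ put $\delta_w(\pi) := \sum_k d_w(b_{\pi_k})$.
If $\pi$ is standard, then $\delta_w(\pi) \preceq d_w(b_\pi)$ by Lemma \ref{lem:inequalities} (3).

\begin{proposition}
\label{prop:comparison}
Let $\pi \in B(\eta)$, $\pi' \in \widehat B(\eta)$, $i \in I$ and $n \ge 0$.
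Assume that $\delta_w(\pi') \preceq d_w(b_\pi) + n\alpha_i$ for all $w \in W$.
Then, for all $t \in [0,1]$ and all rational $x \in [0,1)$:
\begin{enumerate}
\item $\pi'(t) \succeq \pi(t) - n\alpha_i$;
\item if $\pi'(x) - \pi(x) \in \bbR\alpha_i$, then $\tau_{\pi'}(x) \le s_i \star \tau_\pi(x)$;
\item if $\pi'(x) - \pi(x) = -n\alpha_i$, then $\tau_{\pi'}(x) \le \tau_\pi(x)$.
\end{enumerate}
In particular, $\pi' \succeq_+ \pi$ if $n = 0$.
\end{proposition}
\begin{proof}
Choose a rational $\varepsilon > 0$ such that $\eta$, $\pi$ and $\pi'$ are linear on $[x,x+\varepsilon]$, and choose $w$ touching $\pi$ on this interval.
Then $w$ represents $\tau_\pi(x)$, and $d_w(b_\pi) = w\eta(x) - \pi(x)$.

Cut $\pi'$ at $x$ and at $x + \varepsilon$, using a common dilation $m$.
The middle piece is the extremal element $c$ of weight $\tau_{\pi'}(x)\mu$ in $B(\mu)$, where $\mu$ is a positive multiple of the relevant $\lambda_k$.
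We apply Lemma \ref{lem:inequalities} (3) to split $m\,\delta_w(\pi')$ among the pieces, part (2) to the pieces before $x$, and part (1) to those after $x + \varepsilon$.
This gives
\[
    m\,\delta_w(\pi') \succeq m\bigl( w\eta(x) - \pi'(x) \bigr) + d_w(c).
\]
Together with the hypothesis we obtain
\[
    0 \preceq d_w(c) \preceq m\bigl( \pi'(x) - \pi(x) + n\alpha_i \bigr).
\]
This proves (1) by continuity.
In case (2) it shows that $d_w(c)$ is a multiple of $\alpha_i$, so the extremal vector $G_\mu(c)$ lies in $\sum_p f_i^pV_w(\mu)$.
In case (3) it shows that $G_\mu(c) \in V_w(\mu)$.
Both claims now follow from (\ref{eq:demazure}).
For the last statement apply (3) at the first time the paths part.
\end{proof}

\subsection{Action of the Chevalley generators}
\label{sec:action}

We write $u_\pi$ and $\phi_\pi$ for the basis vectors with index $b_\pi$.

\begin{theorem}
\label{thm:action}
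Let $\{u_b\}$ be adapted and $\pi \in B(\eta)$.
\begin{enumerate}
\item If $u_{\pi'}$ occurs in $f_i^{(n)}u_\pi$, then the conclusions of Proposition \ref{prop:comparison} hold for $i$ and $n$.
\item If $u_{\pi'}$ occurs in $e_iu_\pi$, then they hold for $n = 0$ and every index $j \in I$.
\item If $\pi$ rises by $n$ for the index $i$, then the coefficient of $u_{\cf_i^n\pi}$ in $f_i^{(n)}u_\pi$ is
\[
    \qbinom{\ceps_i(\pi)+n}{n}_i .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (1) and (2) follow from Lemma \ref{lem:support} and Proposition \ref{prop:comparison}.

For (3) let $b$ and $c$ correspond to $\pi$ and $\cf_i^n\pi$, and let $y$ be the time at which the reflected part ends.
Choose $w$ touching $\pi$ on a short interval ending at $y$.
As $H_i$ is strictly increasing there, we have $s_iw > w$.
Let $r = \ell(w)$ and use the strings attached to $w$.
We claim that
\begin{equation}
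\label{eq:claim}
    a_k(c) = a_k(b) \ \ (k \le r), \qquad c^{(r)} = \tf_i^n(b^{(r)}), \qquad \epsilon_i(b^{(r)}) = \ceps_i(\pi).
\end{equation}

Cut at $y$, and write $S_mb \mapsto b' \otimes b''$.
On $[0,y]$ the function $H_i$ first decreases weakly and then increases weakly by $n$.
Therefore
\[
    \epsilon_i(b') = m\,\ceps_i(\pi), \qquad S_mc \mapsto c' \otimes b'' \quad\text{with}\quad c' = \tf_i^{mn}b' .
\]
Since $w$ touches $\pi$ at $y$, Proposition \ref{prop:two-factors} gives $b' \in B^w(\lambda')$ and $b'' \in B_w(\lambda'')$.
By (D3) the whole $i$-string through $b'$ lies in $B^w(\lambda')$.
By Lemma \ref{lem:inequalities} (2), each step along this string changes $d_w$, so it falls under the second alternative of (E1).
Using (E2) at the top of the string we get
\[
    a_k(c') = a_k(b') \ \ (k \le r), \qquad c'^{(r)} = \tf_i^{mn}(b'^{(r)}), \qquad \epsilon_i(b'^{(r)}) = \epsilon_i(b').
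\]
Proposition \ref{prop:two-factors} also gives $a(S_mb) = a(b') + a(b'')$ and $a(S_mc) = a(c') + a(b'')$.
Moreover $a_k(b'') = 0$ for $k > r$.
Hence the three identities remain true with $S_mb$ and $S_mc$ in place of $b'$ and $c'$, the last one in the form $\epsilon_i((S_mb)^{(r)}) = m\,\ceps_i(\pi)$.
Dividing by $m$ proves (\ref{eq:claim}).

Now Lemma \ref{lem:strings} (2) shows that $\phi_c(f_i^{(n)}u_b) = \phi_{c^{(r)}}(f_i^{(n)}u_{b^{(r)}})$, and (\ref{eq:left}) evaluates the right-hand side.
\end{proof}

\begin{remark}
Let $x < 1$ be maximal such that $\pi' - \pi$ stays in $\bbR\alpha_i$ on $[0,x]$.
Then $x$ is rational and $\tau_{\pi'}(x) \notin \{\tau_\pi(x), s_i\tau_\pi(x)\}$, so the Bruhat inequalities are strict at $x$.
Thus Theorem \ref{thm:action} contains both conjectures of \cite[Section 3.4]{Roh}.
It says more, since the inequalities also hold at every later rational time at which the difference returns to $\bbR\alpha_i$.
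\end{remark}

\subsection{Base change and standard monomials}
\label{sec:base-change}

\begin{theorem}
\label{thm:base-change}
Let $\{u_b\}$ be adapted. For all $\pi \in B(\eta)$ and all choices in the definition of $F(\pi)$,
\[
    F(\pi)v_\lambda = u_\pi + \sum_{\pi' \triangleleft \pi} c_{\pi,\pi'}u_{\pi'} .
\]
\end{theorem}
\begin{proof}
We use induction on $|b_\pi|$; for $\pi = \eta$ there is nothing to prove.
Write $F(\pi) = f_i^{(n)}F(\kappa)$ with $\kappa = \ce_i^{\max}\pi$.
Then $\ceps_i(\kappa) = 0$, the path $\kappa$ rises by $n$, and $\pi = \cf_i^n\kappa$.
Let $y$ be the time at which the reflected part ends.
By Theorem \ref{thm:action} (3), $u_\pi$ has coefficient $1$ in $f_i^{(n)}u_\kappa$.
So it suffices to prove the following.
If $\kappa' \trianglelefteq \kappa$ and $u_{\pi'}$ occurs in $f_i^{(n)}u_{\kappa'}$, then either $(\kappa',\pi') = (\kappa,\pi)$ or $\pi' \triangleleft \pi$.

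Let $x$ be maximal such that $\kappa' = \kappa$ and $\pi' = \pi$ on $[0,x]$, and assume $x < 1$.
In what follows all directions are taken at $x$.
We have $\tau_{\kappa'} \le \tau_\kappa$, and by maximality we cannot have both $\tau_{\kappa'} = \tau_\kappa$ and $\tau_{\pi'} = \tau_\pi$.
Moreover $\pi'(x) - \kappa'(x) = \pi(x) - \kappa(x)$ lies in $\bbR\alpha_i$.

If $x \ge y$, this difference is $-n\alpha_i$, and Theorem \ref{thm:action} (1) gives
\[
    \tau_{\pi'} \le \tau_{\kappa'} \le \tau_\kappa = \tau_\pi .
\]
One of the inequalities is strict, so $\pi' \triangleleft \pi$.

If $x < y$, then $\tau_\pi = s_i\tau_\kappa \ge \tau_\kappa$, and Theorem \ref{thm:action} (1) gives
\[
    \tau_{\pi'} \le s_i \star \tau_{\kappa'} \le s_i \star \tau_\kappa = \tau_\pi .
\]
Equality throughout would force $\tau_{\kappa'} \in \{\tau_\kappa, s_i\tau_\kappa\}$, hence $\tau_{\kappa'} = \tau_\kappa$, which is excluded.
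Again $\pi' \triangleleft \pi$.
\end{proof}

\begin{corollary}
\label{cor:path-vectors}
Let $\{u_b\}$ and $\{u'_b\}$ be adapted.
\begin{enumerate}
\item $u'_\pi - u_\pi$ is a linear combination of the $u_{\pi'}$ with $\pi' \succeq_+ \pi$ and $\pi' \neq \pi$.
\item In the classical setting and for $\eta = \pi_\lambda$, there are roots of unity $\zeta_\pi$ such that
\[
    p_\pi = \zeta_\pi\phi_\pi + \sum_{\pi' \triangleright \pi} z_{\pi,\pi'}\phi_{\pi'} .
\]
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) the support is given by Lemma \ref{lem:support} (2) and Proposition \ref{prop:comparison}.
The diagonal coefficient is $1$ because both bases are unitriangular with respect to the path monomials.
For (2) invert the base change of Theorem \ref{thm:base-change} and use (\ref{eq:path-vectors}).
\end{proof}

Now let $\eta = \eta_1 * \eta_2$, where $\eta_1$ and $\eta_2$ are concatenations of straight-line paths to dominant weights.

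\begin{theorem}
\label{thm:products}
Let $\{u_b\}$ be adapted in the classical setting, and let $\pi_1 \in B(\eta_1)$ and $\pi_2 \in B(\eta_2)$.
Then $\phi_{\pi_1}\phi_{\pi_2}$ is a linear combination of the $\phi_\pi$ with $\pi \in B(\eta)$ and $\pi_1*\pi_2 \succeq_+ \pi$.
If $\pi_1*\pi_2$ is standard, then $\phi_{\pi_1*\pi_2}$ has coefficient $1$.
\end{theorem}
\begin{proof}
If $\phi_\pi$ occurs, then $u_{\pi_1} \otimes u_{\pi_2}$ occurs in $\psi(u_\pi)$.
Lemma \ref{lem:support} (3) gives
\[
    \delta_w(\pi_1*\pi_2) \preceq d_w(b_{\pi_1}) + d_w(b_{\pi_2}) \preceq d_w(b_\pi)
\]
for all $w$, and Proposition \ref{prop:comparison} applies with $n = 0$.
If $\pi_1*\pi_2$ is standard, then by Lemma \ref{lem:diagonal} and Proposition \ref{prop:two-factors} its string is $a(b_{\pi_1}) + a(b_{\pi_2})$ for a suitable sequence.
We conclude by Lemma \ref{lem:strings} (3).
\end{proof}

By induction on $N$, the products $\phi_{\pi_1}\cdots\phi_{\pi_N}$ with $\pi_1 * \dots * \pi_N$ standard form a basis of the graded dual of $V(\lambda)$.
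Every other product straightens to standard ones whose paths are lexicographically larger and pointwise lower.
So each adapted basis gives a standard monomial theory.

\subsection{The Mirkovi\'c-Vilonen, semicanonical and quiver Hecke bases}
\label{sec:examples}

We work in the classical setting.
Call a biperfect basis \emph{positive} if each $\phi_b$ is non-negative on all monomials in the $f_i$, and the structure constants of the $\phi_b$ are non-negative.

\begin{proposition}
\label{prop:positive}
Every positive biperfect basis is adapted.
\end{proposition}
\begin{proof}
Let $g = g_0f_{j_r}^{p_r}\cdots f_{j_1}^{p_1}$, where $g_0$ is a monomial of degree $\mu$, and suppose $\phi_b(g) \neq 0$.
By Lemma \ref{lem:criterion} it suffices to show $\mu \succeq |b^{(r)}|$.
We use induction on $r$; for $r = 0$ we have $\mu = |b|$.

Let $c = \tf_{j_1}^{a_1(b)}b_\infty$.
Then $a(b) = a(b^{(1)}) + a(c)$, so $\phi_b$ occurs in $\phi_{b^{(1)}}\phi_c$ by Lemma \ref{lem:strings} (3).
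Positivity gives $(\phi_{b^{(1)}}\phi_c)(g) > 0$.
Hence $\phi_{b^{(1)}}$ is non-zero on a subword
\[
    g' = g_0'f_{j_r}^{p'_r}\cdots f_{j_1}^{p'_1}
\]
of $g$, where $g_0'$ is a subword of $g_0$.
Since $\epsilon^*_{j_1}(b^{(1)}) = 0$, we have $p_1' = 0$.
The induction hypothesis for $b^{(1)}$ and $(j_2,\dots,j_r)$ shows that the degree of $g_0'$ is $\succeq |b^{(r)}|$.
\end{proof}

We quote the following properties of the three bases.

\subsubsection*{Mirkovi\'c-Vilonen basis}
For $\frakg$ of finite type, the stable Mirkovi\'c-Vilonen cycles define a basis $\{\phi_b\}$ of $U^\vee$ that is dual to a biperfect basis.
The matrix coefficients of the Chevalley generators and the structure constants are intersection multiplicities, and hence non-negative \cite{BKK}.

\subsubsection*{Quiver Hecke algebras}
Over any field, the classes of the simple graded modules $L(b)$, taken up to shift, form a basis $\{\phi_b\}$ of $U^\vee$ that is dual to a biperfect basis \cite{KL,LV}.
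The values of $\phi_b$ on monomials are the dimensions of the weight spaces of $L(b)$.
The structure constants are composition multiplicities of induced modules.

\subsubsection*{Semicanonical basis}
For symmetric $\frakg$, the elements $b \in B(\infty)$ index the irreducible components of the varieties of nilpotent modules over the preprojective algebra \cite{KS}, and the semicanonical basis is biperfect \cite{Lus00}.
Let $M$ be a generic module in the component $b$.
Then $\phi_b(f_{k_1}\cdots f_{k_p})$ is the Euler characteristic of the variety of composition series of $M$ whose factors, from top to bottom, are the simple modules $S_{k_1},\dots,S_{k_p}$.

Define $M_0 = 0$, and let $M_k/M_{k-1}$ be the $S_{j_k}$-isotypic part of the socle of $M/M_{k-1}$.
Then $M/M_k$ is generic in the component $b^{(k)}$ \cite{KS}; see also \cite{GLS}.
We write $\operatorname{soc}_wM := M_r$, so that $d_w(b) = \underline{\dim}\, M/\operatorname{soc}_wM$.

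\begin{theorem}
\label{thm:examples}
These three bases are adapted.
\end{theorem}
\begin{proof}
The first two are positive, so Proposition \ref{prop:positive} applies.

For the semicanonical basis, suppose that $\phi_b(g) \neq 0$ for a monomial $g$ as in the proof of that proposition.
Then $M$ has submodules $0 = M'_0 \subseteq \dots \subseteq M'_r$ such that $M'_k/M'_{k-1}$ is a direct sum of copies of $S_{j_k}$ and $\underline{\dim}\, M/M'_r = \mu$.
If $M'_{k-1} \subseteq M_{k-1}$, then the image of $M'_k$ in $M/M_{k-1}$ is a sum of copies of $S_{j_k}$, so $M'_k \subseteq M_k$.
Thus $M'_r \subseteq \operatorname{soc}_wM$ and $\mu \succeq d_w(b)$.
Lemma \ref{lem:criterion} applies.
\end{proof}

Theorem \ref{thm:legendre} now takes a module-theoretic form.

\begin{corollary}
\label{cor:nilpotent}
Let $\frakg$ be symmetric, $b \in B(\lambda)$, and let $M$ be a generic module in the component $b$.
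Then
\[
    \pi_b(t) = \max_{w \in W}\bigl( w\eta(t) - \underline{\dim}\, M/\operatorname{soc}_wM \bigr).
\]
\end{corollary}

\begin{remark}
Two questions are left open.
We do not know whether the conclusion of Theorem \ref{thm:base-change} holds for biperfect bases that are not adapted.
We have also not treated dominant paths $\eta$ that have non-dominant directions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BW} H.~Bao and W.~Wang, \emph{Canonical bases in tensor products revisited}, Amer. J. Math. 138 (2016).

\bibitem{Bau} P.~Baumann, \emph{The canonical basis and the quantum Frobenius morphism}, preprint, 2012.

\bibitem{BGL} P.~Baumann, S.~Gaussent and P.~Littelmann, \emph{Bases of tensor products and geometric Satake correspondence}, J. Eur. Math. Soc. 26 (2024).

\bibitem{BKK} P.~Baumann, J.~Kamnitzer and A.~Knutson, \emph{The Mirkovi\'c-Vilonen basis and Duistermaat-Heckman measures}, Acta Math. 227 (2021).

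\bibitem{BBO} P.~Biane, P.~Bougerol and N.~O'Connell, \emph{Littelmann paths and Brownian paths}, Duke Math. J. 130 (2005).

\bibitem{CL} P.~Caldero and P.~Littelmann, \emph{Adapted algebras and standard monomials}, arXiv:math/0201026.

\bibitem{CFL} R.~Chiriv\`i, X.~Fang and P.~Littelmann, \emph{Seshadri stratifications and Schubert varieties: a geometric construction of a standard monomial theory}, arXiv:2207.08904.

\bibitem{FO} N.~Fujita and H.~Oya, \emph{A comparison of Newton-Okounkov polytopes of Schubert varieties}, J. Lond. Math. Soc. 96 (2017).

\bibitem{GL} S.~Gaussent and P.~Littelmann, \emph{LS galleries, the path model, and MV cycles}, Duke Math. J. 127 (2005).

\bibitem{GLS} C.~Gei\ss, B.~Leclerc and J.~Schr\"oer, \emph{Kac-Moody groups and cluster algebras}, Adv. Math. 228 (2011).

\bibitem{Kas91} M.~Kashiwara, \emph{On crystal bases of the $q$-analogue of universal enveloping algebras}, Duke Math. J. 63 (1991).

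\bibitem{Kas93} M.~Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. 71 (1993).

\bibitem{Kas96} M.~Kashiwara, \emph{Similarity of crystal bases}, Contemp. Math. 194 (1996).

\bibitem{Kas05} M.~Kashiwara, \emph{Level zero fundamental representations over quantized affine algebras and Demazure modules}, Publ. Res. Inst. Math. Sci. 41 (2005).

\bibitem{KS} M.~Kashiwara and Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997).

\bibitem{Kav} K.~Kaveh, \emph{Crystal bases and Newton-Okounkov bodies}, Duke Math. J. 164 (2015).

\bibitem{KL} M.~Khovanov and A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups I, II}, Represent. Theory 13 (2009); Trans. Amer. Math. Soc. 363 (2011).

\bibitem{LL} V.~Lakshmibai and P.~Littelmann, \emph{Richardson varieties and equivariant $K$-theory}, J. Algebra 260 (2003).

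\bibitem{LV} A.~Lauda and M.~Vazirani, \emph{Crystals from categorified quantum groups}, Adv. Math. 228 (2011).

\bibitem{Lit95} P.~Littelmann, \emph{Paths and root operators in representation theory}, Ann. of Math. 142 (1995).

\bibitem{Lit98} P.~Littelmann, \emph{Contracting modules and standard monomial theory for symmetrizable Kac-Moody algebras}, J. Amer. Math. Soc. 11 (1998).

\bibitem{Lus00} G.~Lusztig, \emph{Semicanonical bases arising from enveloping algebras}, Adv. Math. 151 (2000).

\bibitem{Mar} B.~R.~Marsh, \emph{On canonical bases and standard monomials}, cited from \cite{Roh}.

\bibitem{Qin} F.~Qin, \emph{Dual canonical bases and quantum cluster algebras}, arXiv:2003.13674.

\bibitem{Roh} F.~R\"ohrich, \emph{Base change between canonical basis and path basis}, arXiv:2611.05183.

\bibitem{Sav} A.~Savage, \emph{Geometric and combinatorial realizations of crystal graphs}, Algebr. Represent. Theory 9 (2006).

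\end{thebibliography}

\end{document}
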